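\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem}
\let\subset\subseteq \let\eps\varepsilon
\def\le{\leqslant}\def\ge{\geqslant}
\def\cH{\mathcal H}\def\cP{\mathcal P}\def\cU{\mathcal U}
\def\N{\mathbb N}\def\Z{\mathbb Z}
\def\Ent{\mathbf H}\def\Inf{\mathbf I}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{prob}[theorem]{Problem}
\newtheorem*{Removal}{Removal Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}

\title{The chromatic thresholds of hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The chromatic threshold of a finite family $\cH$ of $k$-uniform hypergraphs is the relative minimum degree above which $\cH$-free hypergraphs have bounded chromatic number. We prove a formula for it which holds for every $k$ and every $\cH$: it is the supremum of the degrees of the $\cH$-free \emph{templates}, where a template consists of a finite $k$-graph, a finite $(k-1)$-graph and $k$ permutations. Thus one type of construction is asymptotically optimal for all $\cH$, and every chromatic threshold can be computed to any given precision. This extends work of Allen, B\"ottcher, Griffiths, Kohayakawa and Morris, who treated $k=2$, and of Gishboliner and Wei, who characterised threshold zero. As applications we find, for every $k$, the smallest positive threshold of a finite family, and we show that the $3$-uniform fan has threshold $8/81$.
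\end{abstract}

\maketitle

\section{Introduction}

A hypergraph with no short cycles can have arbitrarily large chromatic number~\cite{EH}, but such hypergraphs are sparse. Erd\H{o}s and Simonovits~\cite{ES} began the study of how far a forbidden subgraph controls the chromatic number when all degrees are large.

Let $G$ be a $k$-uniform hypergraph, or \emph{$k$-graph}. The \emph{relative degree} of a vertex $v$ is the probability that $v$ and $k-1$ independent uniformly random vertices form an edge. We write $\delta(G)$ for the minimum relative degree, and $\chi(G)$ for the least number of colours in a vertex colouring with no monochromatic edge. The \emph{chromatic threshold} of a finite family $\cH$ of $k$-graphs is
\[
\delta_\chi(\cH):=\inf\big\{d>0:\ \chi \text{ is bounded on the $\cH$-free $k$-graphs $G$ with }\delta(G)\ge d\big\}.
\]
Dividing degrees by $\binom n{k-1}$, as is often done, gives the same number.

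For graphs this parameter is well understood. A construction of Hajnal (see~\cite{ES}) and a theorem of Thomassen~\cite{Tho} give $\delta_\chi(K_3)=1/3$. Larger cliques were handled by Goddard and Lyle~\cite{GL} and Nikiforov~\cite{Nik}. Building on work of Lyle~\cite{Lyle} and of {\L}uczak and Thomass\'e~\cite{LT}, Allen, B\"ottcher, Griffiths, Kohayakawa and Morris~\cite{ABGKM} then determined $\delta_\chi(H)$ for all graphs $H$. When $\chi(H)=r\ge3$ it is one of $\frac{r-3}{r-2}$, $\frac{2r-5}{2r-3}$ and $\frac{r-2}{r-1}$, and each value comes from a specific construction.

The hypergraph problem, which is among the open directions listed in~\cite{ABGKM}, was first studied by Balogh, Butterfield, Hu, Lenz and Mubayi~\cite{BBHLM}. They found many $k$-graphs with threshold zero, and proved bounds for several particular $3$-graphs. Balogh and Lenz~\cite{BL} gave a necessary condition and a sufficient condition for threshold zero, and very recently Gishboliner and Wei~\cite{GW} obtained a complete characterisation of this case. As far as we know, there has been no general description of the positive thresholds, or of the constructions which attain them.

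A short list of values cannot be expected. For $k\ge3$ the Tur\'an density of every finite family is also a chromatic threshold (see Section~\ref{sec:known}). In particular some thresholds are irrational~\cite{BT}, and finding $\delta_\chi(K_4^{(3)})$ is the same as solving Tur\'an's tetrahedron problem. What one can hope for is a description of the extremal constructions, which reduces the threshold to a problem about finite objects. We shall give such a description for every $\cH$.

\begin{definition}[Templates]\label{def:template}
A \emph{template} $T=(B,L,\sigma)$ consists of
\begin{itemize}
\item a $k$-graph $B$ on a finite non-empty set $V$;
\item a $(k-1)$-graph $L$ on $V\times Q$, where $Q$ is a finite non-empty set, such that the points of each edge have distinct first coordinates;
\item permutations $\sigma_1,\dots,\sigma_k$ of $Q$.
\end{itemize}
Let $d(L)$ be the probability that $k-1$ independent uniformly random points of $V\times Q$ form an edge of $L$. The \emph{degree} of $T$ is $\delta(T):=\min\{\delta(B),d(L)\}$, and its \emph{size} is $\max\{|V|,|Q|\}$.
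\end{definition}

A template should be read as a plan for a hypergraph in two parts. The large part is a blow-up of $B$, and the small part has large girth and large chromatic number. Each vertex of the small part labels the large part with elements of $Q$, and then reads off its link from $L$. Along an edge of the small part, the $k$ labellings are the images of a single labelling under $\sigma_1,\dots,\sigma_k$.

The next definition describes the small subgraphs of such a hypergraph. Call $S\subset V(H)$ a \emph{splitting} of the $k$-graph $H$ if every edge meets $S$ in $0$, $1$ or $k$ vertices, and $H[S]$ is a hyperforest (that is, it has no Berge cycle of length at least two).

\begin{definition}[Maps to a template]\label{def:map}
We say that $H$ \emph{maps to} $T$ if there are a splitting $S$, with complement $D$, a function $\phi\colon D\to V$, and functions $f_y\colon D\to Q$ for $y\in S$, such that:
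\begin{enumerate}[label=(\alph*)]
\item $\phi(e)\in B$ for every edge $e\subset D$;
\item $\{(\phi(a),f_y(a)):a\in e\setminus\{y\}\}\in L$ for every edge $e$ with $e\cap S=\{y\}$;
\item every edge inside $S$ has an ordering $(y_1,\dots,y_k)$ such that, for some $\psi\colon D\to Q$, we have $f_{y_j}=\sigma_j\circ\psi$ for all $j\in[k]$.
\end{enumerate}
The template $T$ is \emph{$\cH$-free} if no member of $\cH$ maps to it.
\end{definition}

Whether $T$ is $\cH$-free can be decided by a finite search. We can now state our main result, in which the supremum of the empty set is taken to be $0$.

\begin{theorem}\label{thm:main}
Let $k\ge2$ and let $\cH$ be a finite family of $k$-graphs. Then
\[
\delta_\chi(\cH)=\sup\big\{\delta(T):\ T\text{ is an $\cH$-free template}\big\}.
\]
Moreover, given $\cH$ and a rational $\eps>0$, one can compute an integer $M$ with the following property. If $\tau$ is the largest degree of an $\cH$-free template of size at most $M$, then
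\[
\tau\le\delta_\chi(\cH)\le\tau+\eps,
\]
and every $\cH$-free $k$-graph $G$ with $\delta(G)>\tau+\eps$ satisfies $\chi(G)\le M$.
\end{theorem}

In particular, there is an algorithm which approximates $\delta_\chi(\cH)$ to any given precision. The theorem does not give a closed form, and our bound on $M$ is enormous. It is nevertheless easy to apply by hand, since the resulting problem involves neither colourings nor error terms. For example, the two non-trivial upper bounds of~\cite{ABGKM} follow from it in a few lines, as does the theorem of~\cite{GW}.

No graph has chromatic threshold strictly between $0$ and $1/3$. For hypergraphs, the lower bound on a positive threshold $\delta_\chi(H)$ obtained in~\cite{GW} decays exponentially in $|V(H)|$. Our first application shows that there is a gap above zero in every uniformity, and gives its exact length.

\begin{theorem}\label{thm:gap}
For every $k\ge2$, the smallest positive chromatic threshold of a finite family of $k$-graphs is
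\[
c_k:=\frac{(k-1)!\,k^{(k-1)(k-2)}}{\big((k-1)k^{k-1}+1\big)^{k-1}}.
\]
\end{theorem}

Thus $c_2=1/3$ and $c_3=18/361$. Our second application concerns the \emph{fan}, the $3$-graph with edges $oaa'$, $obb'$, $occ'$ and $abc$. Mubayi and Pikhurko~\cite{MP} studied it as an analogue of the triangle, and showed that its Tur\'an density is $2/9$.

\begin{theorem}\label{thm:fan}
The chromatic threshold of the fan is $8/81$.
\end{theorem}

Here the optimal template uses the Klein four-group rather than the cyclic shifts suggested by Kneser-type constructions. (The bibliography of~\cite{GW} lists a paper on hypergraphs with clique-free shadows which we have not been able to consult. The two explicit optimisations in Section~\ref{sec:explicit} may overlap with it.)

Both inequalities in Theorem~\ref{thm:main} need new arguments. The lower bound in~\cite{LT} rests on the Borsuk--Ulam Theorem, which is not available for arbitrary permutations. We use instead a concentration argument, which we learned from work of Bar-Joseph and Ben-Or~\cite{BB} on coin flipping, and combine it with an interlacing argument in the spirit of shift graphs. (Shift hypergraphs are used in~\cite{GW}.)

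For the upper bound we have to find permutations inside an arbitrary hypergraph of large chromatic number. We colour each vertex by the type of a structure attached to it, a strategy which goes back to~\cite{Lyle} and also appears in~\cite{ABGKM,GW}. We then show that $k$ structures of the same type can be modelled by $k$ translates of one finite structure. This step is a finite relative of the Hoover--Kallenberg equivalence theorem for exchangeable arrays~\cite[Chapter~7]{Kal}, and its proof uses the entropy approach to regularity of Tao~\cite{TaoE}.

\smallskip
\paragraph{\bf Organisation}
Section~\ref{sec:tools} collects the tools we need. In Section~\ref{sec:lower} we turn every template into a hypergraph of large chromatic number. Sections~\ref{sec:forest} and~\ref{sec:model} contain the two ingredients of the converse, and in Section~\ref{sec:proof} we deduce Theorem~\ref{thm:main}. Theorems~\ref{thm:gap} and~\ref{thm:fan} are proved in Section~\ref{sec:explicit}, and Section~\ref{sec:open} lists some open questions.

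\section{Tools and the Removal Lemma}\label{sec:tools}

We use the hypergraph removal lemma~\cite{Gow,NRS,RS} in the following form, due to Tao~\cite[Theorem~1.13]{TaoR}.

\begin{Removal}
For every $p\in\N$ and $\eps>0$ there is a $\rho>0$ such that the following holds. Consider the uniform measure on a product of at most $p$ finite non-empty sets. Let $E_1,\dots,E_s$, where $s\le p$, be events such that $E_i$ depends only on a set $I_i$ of coordinates. If $\Pr(\bigcap_iE_i)\le\rho$, then there are events $E_i'\subset E_i$, with $E'_i$ depending only on the coordinates in $I_i$, such that $\Pr(E_i\setminus E_i')\le\eps$ for all $i$ and $\bigcap_iE_i'=\emptyset$.
\end{Removal}

In~\cite{TaoR} the sets $I_i$ are distinct and of equal size. This can be arranged by adding to each of them some new coordinates which range over one-point sets. The proof is effective, so $\rho$ is computable from $p$ and $\eps$.

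The next lemma is also standard~\cite{NR,FV}.

\begin{lemma}\label{lem:sparse}
Let $h,C\in\N$, let $A$ be a finite set and let $E\subset A^k$. Suppose that every $C$-colouring of $A$ makes some tuple in $E$ monochromatic. Then there are a $k$-graph $A'$, with $\chi(A')>C$ and no cycle of length at most $h$, and a map $V(A')\to A$ which sends some ordering of each edge of $A'$ into $E$.
\end{lemma}

\begin{proof}
Replace each element of $A$ by $m$ copies, where $m$ is large. Select each $k$-set which lies over a tuple in $E$ independently with probability $m^{1-k+1/(2h)}$. With high probability there are fewer than $m$ cycles of length at most $h$. By Chernoff's inequality, with high probability every choice of at least $m/C$ copies of each entry of a tuple in $E$ spans more than $m$ edges. Delete an edge from each short cycle. Given a $C$-colouring of the result, give each element of $A$ the colour most frequent among its copies. A monochromatic tuple in $E$ then yields a monochromatic edge.
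\end{proof}

We shall use the bounded differences inequality~\cite{McD} several times. One of its consequences is that, if $\cU\subset Q^n$ has density at least a fixed $\alpha>0$, then all but a $o(1)$ proportion of $Q^n$ is within Hamming distance $n^{2/3}$ of $\cU$, as $n\to\infty$.

\subsection{Notation}
The \emph{density} of a $j$-graph is the probability that $j$ independent uniformly random vertices form an edge. The \emph{shadow} of a hypergraph is the graph of pairs which lie in a common edge.

We write $\Ent$ for entropy and $\Inf$ for mutual information. Distances between probability laws are total variation distances. Pinsker's inequality bounds this distance by the square root of the relative entropy. In particular, the expected distance between the laws of $X$ given $(Y,Z)$ and of $X$ given $Z$ is at most $\sqrt{\Inf(X;Y\mid Z)}$.

\section{From templates to hypergraphs}\label{sec:lower}

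In this section we prove the following proposition, which gives the lower bound in Theorem~\ref{thm:main}.

\begin{prop}\label{prop:lower}
Let $T$ be a template, let $h,C\in\N$ and let $\eps>0$. There is a $k$-graph $G$ with $\delta(G)\ge\delta(T)-\eps$ and $\chi(G)>C$, such that every subgraph of $G$ with at most $h$ vertices maps to $T$.
\end{prop}

We would like the small part of $G$ to consist of labellings $F$, with edges $(\sigma_1F,\dots,\sigma_kF)$. In general this hypergraph has small chromatic number, so we allow each vertex to erase a few labels. The difficulty is that a vertex has many neighbours, and between them they might erase everything. We prevent this by attaching to each vertex a nested sequence of small sets, which contain the erasures of all nearby vertices.

Let $W=V\times[N]$, where $N$ is large, let $n=|W|$, and let $\pi\colon W\to V$ be the projection. Given a function $f$ from a subset of $W$ to $Q$, let $L(f)$ be the $(k-1)$-graph on $W$ whose edges are the $(k-1)$-sets $e$ in the domain of $f$ with $\{(\pi(a),f(a)):a\in e\}\in L$. Call $F\in Q^W$ \emph{typical} if $L(F)$ has density at least $d(L)-\eps/3$. For a random $F$ the expected density is $d(L)$, so by the bounded differences inequality all but a $o(1)$ proportion of $Q^W$ is typical.

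Set $b_1=C\lceil n^{2/3}\rceil$ and $b_{t+1}=(Ck+1)b_t$, and note that $b_h=o(n)$. A \emph{$t$-chain} is a tuple $(f;J_1,\dots,J_t)$, where $J_1\subset\dots\subset J_t\subset W$, $|J_s|\le b_s$ for each $s$, and $f\colon W\setminus J_1\to Q$. The argument for the next lemma is that of Bar-Joseph and Ben-Or~\cite{BB}.

\begin{lemma}\label{lem:hide}
For every $C$-colouring of the $1$-chains there is a colour $\gamma$ with the following property. For all but a $1/(2k)$ proportion of $F\in Q^W$, some $1$-chain of the form $(F|_{W\setminus J};J)$ has colour $\gamma$.
\end{lemma}

\begin{proof}
Let $\cU_\gamma$ be the set of $F$ for which no such chain has colour $\gamma$, and suppose that every $\cU_\gamma$ has density greater than $1/(2k)$. Since $n$ is large, some $F$ is within distance $n^{2/3}$ of a point $F_\gamma\in\cU_\gamma$ for every $\gamma$. Let $J$ be the set of coordinates at which $F$ differs from some $F_\gamma$, so $|J|\le b_1$. If $\gamma$ is the colour of $(F|_{W\setminus J};J)$, then $F_\gamma\notin\cU_\gamma$, because $F_\gamma$ agrees with $F$ outside $J$. This is a contradiction.
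\end{proof}

Let $A$ be the set of $h$-chains $(f;J_1,\dots,J_h)$ such that $L(f|_{W\setminus J_h})$ has density at least $d(L)-2\eps/3$. Let $E\subset A^k$ consist of the $k$-tuples of chains $(f^j;J_1^j,\dots,J_h^j)$, $j\in[k]$, such that
\begin{enumerate}[label=(E\arabic*)]
\item $J_t^i\subset J_{t+1}^j$ for all $i,j\in[k]$ and $t<h$;
\item for some $F\in Q^W$ we have $f^j=\sigma_j\circ F$ on $W\setminus J_1^j$ for all $j\in[k]$.
\end{enumerate}

\begin{lemma}\label{lem:interlace}
Every $C$-colouring of $A$ makes some tuple in $E$ monochromatic.
\end{lemma}

\begin{proof}
Extend the colouring arbitrarily to all $h$-chains. We colour the $t$-chains for $t=h-1,\dots,1$ in turn. Say that $x=(f;J_1,\dots,J_t)$ \emph{forces} $\gamma$ if, for every $I\subset W$ with $|I|\le kb_t$, there is a set $J_{t+1}\supseteq I$ which extends $x$ to a $(t+1)$-chain of colour $\gamma$.

Every $x$ forces some colour. Indeed, suppose that for each $\gamma$ the condition fails for a set $I_\gamma$. Then $J_t\cup\bigcup_\gamma I_\gamma$ has size at most $b_{t+1}$, so it extends $x$ to a $(t+1)$-chain, and no colour is possible for this chain. We give $x$ a colour which it forces.

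Now let $\gamma$ be given by Lemma~\ref{lem:hide}. If $F$ is uniformly random then so is each $\sigma_j\circ F$. We may therefore choose $F$ such that, for every $j$, the function $\sigma_j\circ F$ is typical and has a restriction $f^j$ which belongs to a $1$-chain $(f^j;J_1^j)$ of colour $\gamma$.

Given $t$-chains of colour $\gamma$ for $j\in[k]$, extend each of them to a $(t+1)$-chain of colour $\gamma$ with $J_{t+1}^j\supseteq\bigcup_iJ_t^i$. The resulting $h$-chains satisfy (E1) and (E2). They belong to $A$ because each $\sigma_j\circ F$ is typical and $b_h=o(n)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $A'$ be given by Lemmas~\ref{lem:sparse} and~\ref{lem:interlace}, and write $(f^y;J_1^y,\dots,J_h^y)$ for the image in $A$ of a vertex $y$ of $A'$. The vertex set of $G$ is the disjoint union of $V(A')$ and $W\times[m]$, where $m$ is very large. Its edges are
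\begin{itemize}
\item the edges of $A'$;
\item the $k$-subsets of $W\times[m]$ which project to an edge of $B$;
\item the sets $\{y\}\cup e$, where $y\in V(A')$ and $e$ is a $(k-1)$-subset of $W\times[m]$ which projects to an edge of $L(f^y|_{W\setminus J_h^y})$.
\end{itemize}
Then $\chi(G)>C$, and $\delta(G)\ge\delta(T)-\eps$ if $m$ is large enough.

Let $H\subset G$ have at most $h$ vertices. The set $S=V(H)\cap V(A')$ is a splitting of $H$. Let $\phi$ be the projection from $D=V(H)\setminus S$ to $V$, so that (a) holds. Order each edge inside $S$ so that it is sent into $E$. It remains to define $f_y(a)$, which we do separately for each $a\in D$ and each component $K$ of $H[S]$. Let $\bar a$ be the projection of $a$ to $W$.

Suppose that $\bar a\notin J_h^z$ for some $z\in K$. Every $y\in K$ is at distance less than $h$ from $z$, so $J_1^y\subset J_h^z$ by (E1). We may therefore set $f_y(a)=f^y(\bar a)$ for all $y\in K$. By (E2) these values satisfy (c).

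Otherwise, no edge of $H$ contains both $a$ and a vertex of $K$. We then choose any values $f_y(a)$, $y\in K$, which satisfy (c). This is possible since $K$ is a hypertree and the $\sigma_j$ are permutations.

Condition (b) involves only values of the first kind, and so it holds by the definition of $G$.
\end{proof}

\section{Hyperforests}\label{sec:forest}

We now turn to the upper bound. In this section we attach to each vertex of a $k$-graph a bounded list of relations, which record the hyperforests that can be grown from it.

Fix $\cH$, and choose $h\ge k$ so that we may assume $V(H)\subset[h]$ for all $H\in\cH$. For every $H\in\cH$ and every splitting $S$ of $H$, fix a \emph{root} in each component of $H[S]$. The \emph{top} of an edge $e$ of $H[S]$ is its vertex closest to the root, and $e$ is a \emph{child edge} of its top. Vertices and edges belonging to different pairs $(H,S)$ are regarded as different.

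Let $G$ be a $k$-graph with vertex set $U$. For $x\in U$, and for each vertex $y$ and edge $e$ of $H[S]$, we define subsets $R_y(x)$ and $R_e(x)$ of $U^h$ recursively, starting from the leaves.
\begin{itemize}
\item $u\in R_y(x)$ if $\{x\}\cup\{u_a:a\in e\setminus\{y\}\}\in G$ for every edge $e$ of $H$ with $e\cap S=\{y\}$, and $u\in R_e(x)$ for every child edge $e$ of $y$.
\item If $e$ has top $y$, then $u\in R_e(x)$ if there are $h$ bijections $\theta$ from $e$ onto edges of $G$, with $\theta(y)=x$ and with images pairwise meeting only in $x$, each of which satisfies $u\in R_z(\theta(z))$ for all $z\in e\setminus\{y\}$.
\end{itemize}
For a root $y$, let $R_y^*$ be the set of $u$ which lie in $R_y(x)$ for at least $h$ vertices $x$.

\begin{obs}\label{obs:embed}
Suppose that $u\in U^h$ has distinct entries, that $\{u_a:a\in e\}\in G$ for every edge $e$ of $H$ disjoint from $S$, and that $u\in R_y^*$ for every root $y$ of $H[S]$. Then $H\subset G$.
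\end{obs}

\begin{proof}
Send each $a\notin S$ to $u_a$. Embed $H[S]$ from the roots outwards, always sending $y$ to a vertex $x$ with $u\in R_y(x)$. At each step there are $h$ options whose new vertices are disjoint, and fewer than $h$ vertices have been used.
\end{proof}

Say that an edge $e'$ of $G$ is \emph{$\mu$-good} if the following sets have density at most $\mu$ in $U^h$, for every pair $(H,S)$:
\begin{enumerate}[label=(\roman*)]
\item $\bigcap_{z\in e\setminus\{y\}}R_z(\theta(z))\setminus R_e(\theta(y))$, for each edge $e$ of $H[S]$, with top $y$, and each bijection $\theta\colon e\to e'$;
\item $R_y(x)\setminus R_y^*$, for each root $y$ and each $x\in e'$.
\end{enumerate}
The following lemma takes the place of the booster argument of~\cite{LT,ABGKM}. A cover by a digraph of bounded out-degree is used in a similar way in~\cite[Lemma~3.6]{GW}.

\begin{lemma}\label{lem:good}
For every $\mu>0$ there is an $M_0=M_0(\cH,\mu)$ such that every $k$-graph has an $M_0$-colouring in which all monochromatic edges are $\mu$-good.
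\end{lemma}

\begin{proof}
Let $m=\lceil h/\mu\rceil$. Among any $m$ sets of density greater than $\mu$, some $h$ have a common point.

Fix a root $y$. If (ii) failed for $m$ vertices $x$, then some $u\notin R_y^*$ would lie in $h$ of the sets $R_y(x)$, contrary to the definition of $R_y^*$. So only a bounded number of vertices violate (ii), and we give each of them a colour of its own.

Now fix $e$, with top $y$, and a vertex $x$. Consider the bijections $\theta$ with $\theta(y)=x$ for which (i) fails, and take a maximal family of them whose images pairwise meet only in $x$. If it had $m$ members, then some $u\notin R_e(x)$ would lie in $h$ of the corresponding sets, contrary to the definition of $R_e(x)$. So its images cover fewer than $km$ vertices other than $x$, and by maximality every failing edge contains one of these. Draw an arc from $x$ to each of them.

Doing this for all $e$ and $x$ gives a digraph of bounded out-degree. Its underlying graph has a proper colouring with a bounded number of colours, and in this colouring no edge violating (i) is monochromatic. The product of the two colourings is as required.
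\end{proof}

\section{The regularity argument}\label{sec:model}

This section explains where the permutations come from. Fix $N\in\N$, and let $\cP$ be the family of non-empty subsets of $[N]$.

A \emph{system} on a finite set $U$ is a family $X=(X_A)_{A\in\cP}$ of functions on $U^N$, in which $X_A$ depends only on the coordinates in $A$. Its \emph{size} is the largest number of values taken by any $X_A$. We regard the $X_A$ as random variables, by evaluating them at a uniformly random $u\in U^N$. We write
\[
X_{<A}=(X_{A'}:A'\subsetneq A)\qquad\text{and}\qquad X_{\not\supseteq A}=(X_{A'}:A'\not\supseteq A).
\]
A system $X'$ \emph{refines} $X$ if each $X_A$ is a function of $X'_A$. A permutation of $Q$ acts on $Q^N$ coordinatewise.

\begin{prop}\label{prop:model}
For all $k,N,K\in\N$ and $\lambda>0$ there is an $M_1$ such that the following holds. Let $U$ be a finite non-empty set and let $\beta\colon U^N\to[K]$. Then the systems on $U$ with values in $[K]$ can be coloured with $M_1$ colours in such a way that, whenever $g^1,\dots,g^k$ have the same colour, there exist a set $Q$ with $|Q|\le M_1$ and a random triple $(b,\gamma,\sigma)$ with these properties.

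We have $b\in[K]$, $\gamma$ is a system on $Q$ with values in $[K]$, and $\sigma$ is a $k$-tuple of permutations of $Q$. If $u\in U^N$ and $t\in Q^N$ are uniformly random, with $t$ independent of the triple, then the laws of
\[
\big(\beta(u),g^1(u),\dots,g^k(u)\big)\qquad\text{and}\qquad\big(b,\gamma(\sigma_1t),\dots,\gamma(\sigma_kt)\big)
\]
are at distance at most $\lambda$.
\end{prop}

We begin with a form of the hypergraph regularity lemma. Say that $X$ is \emph{$(\eps,m)$-closed} if
\[
\Inf(X_A;Y_{\not\supseteq A}\mid X_{<A})\le\eps
\]
for every $A\in\cP$ and every system $Y$ of size at most $m$.

\begin{lemma}\label{lem:closed}
Fix $N$ and $\eps>0$. For every $m_0\in\N$ and $F\colon\N\to\N$ there is an $m^*=m^*(m_0,F)$ such that every system of size at most $m_0$ has a refinement which, for some $m\le m^*$, has size at most $m$ and is $(\eps,F(m))$-closed.
\end{lemma}

\begin{proof}
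Put $m_{s+1}=m_sF(m_s)^{2^N}$. Suppose that $X$ has size at most $m_s$ and is not $(\eps,F(m_s))$-closed, and let $A$ and $Y$ witness this. The coordinates $u'$ outside $A$ are independent of $(X_A,X_{<A})$, so
\[
\eps<\Inf(X_A;Y_{\not\supseteq A},u'\mid X_{<A})=\Inf(X_A;Y_{\not\supseteq A}\mid X_{<A},u').
\]
Fix a value of $u'$ for which the last information exceeds $\eps$. For $A'\not\supseteq A$, the function $Y_{A'}$ now depends only on the coordinates in $A\cap A'\subsetneq A$. Append it to $X_{A\cap A'}$, unless $A\cap A'$ is empty.

The new system has size at most $m_{s+1}$, and $\Ent(X_A\mid X_{<A})$ has fallen by more than $\eps$. If $A'$ is not a proper subset of $A$, then $X_{A'}$ is unchanged, and so $\Ent(X_{A'}\mid X_{<A'})$ has not increased.

List $\cP$ so that each set precedes its proper subsets. We have shown that each step makes the vector $\big(\lfloor\Ent(X_A\mid X_{<A})/\eps\rfloor\big)_{A\in\cP}$ lexicographically smaller. After $s$ steps its entries are integers between $0$ and $m_s/\eps$. The decreasing sequences obeying these bounds form a finitely branching tree with no infinite path. By K\H{o}nig's lemma this tree is finite, and its height bounds the number of steps.
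\end{proof}

The height of the tree can be found by exhaustive search, so $m^*$ is computable when $F$ is.

\begin{proof}[Proof of Proposition~\ref{prop:model}]
Let $\eps>0$ be small. We write $o(1)$ for quantities which tend to zero with $\eps$, at a rate depending only on $k$ and $N$. Define
\[
F_3(m)=m^*(m^k,\mathrm{id}),\qquad F_2(m)=m^*(mK,F_3),\qquad F_1(m)=\max_{m'\le F_2(m)}F_3(m').
\]

We apply Lemma~\ref{lem:closed} three times. First, regard $\beta$ as a system which is constant except at $A=[N]$. Choose a refinement $\xi$ of it which has size at most $m_1\le m^*(K,F_1)$ and is $(\eps,F_1(m_1))$-closed.

Next, for each system $g$, choose a refinement $\eta$ of $(\xi,g)$ which has size at most $m_2\le F_2(m_1)$ and is $(\eps,F_3(m_2))$-closed. Name its values so that $\eta_A\in[m_1]\times[K]\times[m_2]$, with first two coordinates $\xi_A$ and $g_A$. The colour of $g$ records $m_2$, together with the cell containing the law of $\eta$ in a fixed finite partition of the possible laws into cells of diameter at most $\eps$. The number of colours is bounded.

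Finally, let $g^1,\dots,g^k$ have the same colour, and let $\eta^1,\dots,\eta^k$ be their refinements. Choose a refinement $Z$ of $(\eta^1,\dots,\eta^k)$ which has size at most $m_3\le F_3(m_2)$ and is $(\eps,m_3)$-closed. Since $m_3\le F_3(m_2)\le F_1(m_1)$, for all $A$ and $j$ we have
\begin{equation}\label{eq:three}
\Inf(Z_A;Z_{\not\supseteq A}\mid Z_{<A})\le\eps,\quad
\Inf(\eta_A^j;Z_{<A}\mid\eta^j_{<A})\le\eps,\quad
\Inf(\xi_A;Z_{<A}\mid\xi_{<A})\le\eps.
\end{equation}

Let $p_A(\,\cdot\mid\xi_A,Z_{<A})$ be the conditional law of $Z_A$. Let $r_A(\,\cdot\mid\xi_A,\eta_{<A})$ be the conditional law of $\eta^1_A$ given $\xi_A$ and $\eta^1_{<A}=\eta_{<A}$. For conditions of probability zero these laws are chosen arbitrarily.

\begin{claim}\label{cl:resample}
Sample $\xi$ from its true law. Then, taking the sets $A$ in order of increasing size, sample $Z_A$ from $p_A(\,\cdot\mid\xi_A,Z_{<A})$. The resulting law of $(\xi,Z)$ is at distance $o(1)$ from the true law.
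\end{claim}

\begin{proof}
The relative entropy of the true law with respect to the new one equals
\begin{equation}\label{eq:KL}
\Ent(\xi)+\sum_A\Ent(Z_A\mid\xi_A,Z_{<A})-\Ent(Z).
\end{equation}
By the chain rule, and the first and third inequalities in~\eqref{eq:three},
\begin{align*}
\Ent(Z)&\ge\sum_A\Ent(Z_A\mid Z_{\not\supseteq A})\ge\sum_A\big(\Ent(Z_A\mid Z_{<A})-\eps\big)\\
&\ge\sum_A\big(\Ent(\xi_A\mid\xi_{<A})+\Ent(Z_A\mid\xi_A,Z_{<A})-2\eps\big).
\end{align*}
Also $\Ent(\xi)\le\sum_A\Ent(\xi_A\mid\xi_{<A})$. So~\eqref{eq:KL} is at most $2^{N+1}\eps$, and the claim follows from Pinsker's inequality.
\end{proof}

\begin{claim}\label{cl:kernel}
For each $A$ and $j$, the expected distance between the law of $\eta_A^j$ under $p_A(\,\cdot\mid\xi_A,Z_{<A})$ and the law $r_A(\,\cdot\mid\xi_A,\eta^j_{<A})$ is $o(1)$.
\end{claim}

\begin{proof}
As $\xi_A$ is a function of $\eta^j_A$, the second inequality in~\eqref{eq:three} and the chain rule give $\Inf(\eta^j_A;Z_{<A}\mid\xi_A,\eta^j_{<A})\le\eps$. The first law is therefore within $\sqrt\eps$, on average, of the conditional law of $\eta^j_A$ given $(\xi_A,\eta^j_{<A})$. The laws of $\eta^j$ and $\eta^1$ are within $\eps$ of each other, so this conditional law is within $2\eps$, on average, of $r_A(\,\cdot\mid\xi_A,\eta^j_{<A})$.
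\end{proof}

Choose a bounded integer $q$, and change each $p_A$ and $r_A$ by at most $\eps$ so that all probabilities are multiples of $1/q$. Both claims remain true. By Claim~\ref{cl:resample}, the expectation in Claim~\ref{cl:kernel} may be taken under the new law.

The triple $(b,\gamma,\sigma)$ will be a function of a sample of $\xi$, which we now fix. Let $b$ be the value of $\beta$ determined by $\xi_{[N]}$. Choose functions $P_A(Z_{<A},s)$ and $P'_A(\eta_{<A},s)$ of $s\in[q]$ which, for uniformly random $s$, have laws $p_A(\,\cdot\mid\xi_A,Z_{<A})$ and $r_A(\,\cdot\mid\xi_A,\eta_{<A})$. For $\omega\in[q]^\cP$ define recursively
\[
Z_A(\omega)=P_A\big(Z_{<A}(\omega),\omega_A\big)\qquad\text{and}\qquad\hat\eta_A(\omega)=P'_A\big(\hat\eta_{<A}(\omega),\omega_A\big),
\]
and let $\eta_A^j(\omega)$ be the value of $\eta^j_A$ determined by $Z_A(\omega)$. When $\omega$ is uniformly random, $Z(\omega)$ is sampled as in Claim~\ref{cl:resample}.

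Fix $j$, $A$ and a value $w$ of $\omega_{<A}$. Then $\eta^j_{<A}(\omega)$ is fixed, and $\eta_A^j(\omega)$ is a function of $\omega_A$. Choose a permutation $\pi_{j,A,w}$ of $[q]$ so that
\begin{equation}\label{eq:match}
\eta_A^j(\omega)=P'_A\big(\eta^j_{<A}(\omega),\pi_{j,A,w}(\omega_A)\big)
\end{equation}
for as many values of $\omega_A$ as possible. The proportion of exceptions is the distance between the two laws in Claim~\ref{cl:kernel}.

Define $\alpha_j\colon[q]^\cP\to[q]^\cP$ by $(\alpha_j\omega)_A=\pi_{j,A,\omega_{<A}}(\omega_A)$. This map is triangular, so it is a bijection, and it induces a bijection on the values of $\omega_{<A}$ for each $A$. With probability $1-o(1)$ over $\xi$ and $\omega$, equation~\eqref{eq:match} holds for all $j$ and $A$. Induction on $|A|$ then gives
\begin{equation}\label{eq:translate}
\hat\eta(\alpha_j\omega)=\eta^j(\omega)\qquad\text{for all }j\in[k].
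\end{equation}

It remains to replace the maps $\alpha_j$ by maps which act on one coordinate $v\in[N]$ at a time. Let $Q$ be the set of all families $\theta=(\theta_A)_{A\in\cP}$, where $\theta_A$ is a function from the possible values of $\omega_{<A}$ to $[q]$. Given $t=(t_1,\dots,t_N)\in Q^N$, define $\omega(t)$ recursively by
\[
\omega_A(t)=(t_{\max A})_A\big(\omega_{<A}(t)\big).
\]
Then $\omega_A(t)$ depends only on the $t_v$ with $v\in A$. If $t$ is uniformly random then so is $\omega(t)$, since the functions $(t_{\max A})_A$ are independent and uniform.

Define a permutation $\sigma_j$ of $Q$ by
\[
(\sigma_j\theta)_A(\alpha_jw)=\pi_{j,A,w}\big(\theta_A(w)\big)\qquad\text{for all $A$ and $w$}.
\]
By induction on $|A|$ we have $\omega(\sigma_jt)=\alpha_j\omega(t)$. Let $\gamma_A(t)$ be the second coordinate of $\hat\eta_A(\omega(t))$, so that $\gamma$ is a system on $Q$.

By~\eqref{eq:translate}, with probability $1-o(1)$ each $\gamma(\sigma_jt)$ is the value of $g^j$ determined by $Z(\omega(t))$. The proposition now follows from Claim~\ref{cl:resample}, provided that $\eps$ is small enough.
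\end{proof}

\section{The proof of Theorem~\ref{thm:main}}\label{sec:proof}

Combining the last two sections, we obtain a converse to Proposition~\ref{prop:lower}.

\begin{prop}\label{prop:upper}
For every finite family $\cH$ and every $0<\eps<1$ there is an $M$ such that the following holds. If $G$ is $\cH$-free and $\chi(G)>M$, then there is an $\cH$-free template $T$ of size at most $M$ with $\delta(T)\ge\delta(G)-\eps$.
\end{prop}

We shall record the relations of Section~\ref{sec:forest} on a random sample of vertices, and apply Proposition~\ref{prop:model} to a good edge. This gives a template to which the members of $\cH$ map only rarely. The Removal Lemma then destroys the remaining maps.

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
A \emph{shape} consists of some $H\in\cH$, a splitting $S$ of $H$, and an ordering of each edge of $H[S]$. Let $s$ be an upper bound for the number of pairs consisting of a shape and an edge of its hypergraph $H$. Put $\zeta=\eps/(4k)$, and let $\rho$ be given by the Removal Lemma with $p=h+h^2+2^h$ and error $\zeta^2/(k!\,s)$. Let $\lambda=\min\{\rho/(4h),\eps/8\}$. Choose $N\ge2h^2/\rho$ sufficiently large, then $\mu$ sufficiently small, and finally $M$ sufficiently large. Let $U=V(G)$, and note that $|U|>M$.

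We first define the records of a sample $u\in U^N$. Below, $\iota$ ranges over the injections $[h]\to[N]$. The \emph{base record} $\beta(u)$ consists of
\begin{itemize}
\item the $k$-graph on $[N]$ whose edges are the $k$-sets $A$ with $\{u_a:a\in A\}\in G$;
\item for each root $y$ and each $\iota$, a \emph{$(y,\iota)$-bit}, which is set if $u\circ\iota\in R_y^*$.
\end{itemize}
The \emph{record} of a vertex $x\in U$ is the system $g^x$ in which
\begin{itemize}
\item for $|A|=k-1$, $g_A^x(u)$ is a \emph{link bit}, which is set if $\{x\}\cup\{u_a:a\in A\}\in G$;
\item $g^x_{[N]}(u)$ lists, for each edge $e$ of each $H[S]$ and each $\iota$, an \emph{$(e,\iota)$-bit}, which is set if $u\circ\iota\in R_e(x)$;
\item all other $g^x_A$ are constant.
\end{itemize}
All these functions take values in a set whose size $K$ depends only on $\cH$ and $N$.

Say that a possible value $g$ of a record \emph{satisfies $(y,\iota)$} if the link bit of $\iota(e\setminus\{y\})$ is set for every edge $e$ with $e\cap S=\{y\}$, and the $(e,\iota)$-bit is set for every child edge $e$ of $y$. Thus $g^x(u)$ satisfies $(y,\iota)$ exactly when $u\circ\iota\in R_y(x)$.

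Call a tuple $(b,g^1,\dots,g^k)$ of possible values \emph{sound} if the following hold for all $(H,S)$ and all $\iota$.
\begin{enumerate}[label=(S\arabic*)]
\item If $\iota(e)$ is an edge of $b$ for every edge $e$ of $H$ disjoint from $S$, then the $(y,\iota)$-bit of $b$ is not set for some root $y$ of $H[S]$.
\item Let $(y_1,\dots,y_k)$ be an ordering of an edge $e$ of $H[S]$, with top $y_j$. If $g^i$ satisfies $(y_i,\iota)$ for all $i\ne j$, then the $(e,\iota)$-bit of $g^j$ is set.
\item If $y$ is a root and $g^1$ satisfies $(y,\iota)$, then the $(y,\iota)$-bit of $b$ is set.
\item The $k$-graph of $b$ has minimum relative degree at least $\delta(G)-\eps/4$, and the $(k-1)$-graph given by the link bits of $g^1$ has density at least $\delta(G)-\eps/4$.
\end{enumerate}

Colour each vertex $x$ by its colour in Lemma~\ref{lem:good}, together with the colour of $g^x$ in Proposition~\ref{prop:model}. Since $\chi(G)>M$, there is a monochromatic edge $\{x_1,\dots,x_k\}$, and it is $\mu$-good.

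For a random $u$, the tuple $(\beta(u),g^{x_1}(u),\dots,g^{x_k}(u))$ is sound with probability at least $1-\lambda$. Indeed, (S1) holds by Observation~\ref{obs:embed} whenever the entries of $u$ are distinct, which is very likely as $|U|$ is large. Each instance of (S2) or (S3) fails with probability at most $\mu$. Finally, (S4) fails with probability exponentially small in $N$, by the bounded differences inequality and a union bound over the $N$ vertices.

Let $Q$ and $(b,\gamma,\sigma)$ be given by Proposition~\ref{prop:model}, and call $t\in Q^N$ \emph{sound} if the tuple $(b,\gamma(\sigma_1t),\dots,\gamma(\sigma_kt))$ is. By averaging, we may fix the triple so that all but a $2\lambda$ proportion of $Q^N$ is sound.

Let $T'=(B,L,\sigma)$, where $V=[N]$, $B$ is the $k$-graph of $b$, and $\{(v,t_v):v\in A\}\in L$ if and only if the link bit $\gamma_A(t)$ is set. This is well defined because $\gamma$ is a system. Since $d(L)$ is the average density of the link bits of $\gamma(\sigma_1t)$, condition (S4) gives
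\[
\delta(T')\ge\delta(G)-\eps/4-2\lambda\ge\delta(G)-\eps/2.
\]

Fix a shape. Once $f_z$ is chosen for each root $z$, condition (c) of Definition~\ref{def:map}, with the given orderings, determines all the other $f_y$. Explicitly, $f_y=\pi_y\circ f_z$, where $z$ is the root of the component of $y$, and $\pi_y$ is a permutation of $Q$ which depends only on the shape and $\sigma$.

\begin{claim}\label{cl:rare}
If $\phi$ and the functions $f_z$ for the roots $z$ are chosen independently and uniformly at random, then (a) and (b) both hold with probability at most $\rho$.
\end{claim}

\begin{proof}
Generate $\phi$ as the restriction of a random function $\iota\colon[h]\to[N]$. This fails to be injective with probability at most $h^2/N\le\rho/2$. If it is injective, we may generate $f_z$ by choosing a uniformly random $t^z\in Q^N$ and setting $f_z(a)=t^z_{\iota(a)}$.

Put $t^y=\pi_yt^z$ for each $y$ in the component of $z$. For each ordered edge $e=(y_1,\dots,y_k)$ of $H[S]$, let $t^e$ be the point with $t^{y_j}=\sigma_jt^e$ for all $j$. The points $t^e$, and the points $\sigma_1^{-1}t^z$ for the roots $z$, are uniformly distributed, and there are at most $h$ of them. So they are all sound, except with probability at most $2h\lambda\le\rho/2$.

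Suppose that they are all sound, and that (a) and (b) hold. We show, starting from the leaves, that $\gamma(t^y)$ satisfies $(y,\iota)$ for every $y\in S$. The required link bits are set by (b). For a child edge $e$ of $y$, the $(e,\iota)$-bit is set by induction and (S2), applied to $t^e$.

It now follows from (S3) that the $(z,\iota)$-bit of $b$ is set for every root $z$. Together with (a), this contradicts (S1).
\end{proof}

For each shape, apply the Removal Lemma with coordinates $\phi(a)$ and $f_z(a)$, and with one event for each edge in (a) or (b).

An event from (a) depends only on the uniformly random $k$-tuple $(\phi(a))_{a\in e}$. An event from (b) depends only on $(\phi(a),f_z(a))_{a\in e\setminus\{y\}}$, or equivalently on the uniformly random $(k-1)$-tuple $(\phi(a),f_y(a))_{a\in e\setminus\{y\}}$. So each set $E_i\setminus E_i'$ corresponds to a set of ordered edges of $B$ or of $L$, of density at most $\zeta^2/(k!\,s)$. Delete all these edges. The resulting template is $\cH$-free, and the densities of $B$ and $L$ have each fallen by at most $\zeta^2$.

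At most $\zeta N$ vertices of $B$ have lost more than $\zeta$ from their relative degree. Delete them from $V$, and call the resulting template $T$. It is still $\cH$-free, and $\delta(T)\ge\delta(T')-k\zeta\ge\delta(G)-\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $T$ be an $\cH$-free template. If $h$ is at least the order of every member of $\cH$, then the hypergraphs given by Proposition~\ref{prop:lower} are $\cH$-free. Hence $\delta_\chi(\cH)\ge\delta(T)$.

Conversely, let $M$ be given by Proposition~\ref{prop:upper}, and let $\tau$ be as in the theorem. Every $\cH$-free $G$ with $\chi(G)>M$ satisfies $\delta(G)\le\tau+\eps$, so $\delta_\chi(\cH)\le\tau+\eps$. Letting $\eps\to0$ gives the formula. Finally, every constant chosen in the proof of Proposition~\ref{prop:upper} is computable from $\cH$ and $\eps$.
\end{proof}

\section{Explicit thresholds}\label{sec:explicit}

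Given a template $T$ and $v\in V$, let $P_v$ be the set of $q\in Q$ such that $(v,q)$ lies in an edge of $L$. Let $X=\{v:P_v\neq\emptyset\}$ and $x=|X|/|V|$. Let $\Gamma$ be the graph on $V$ of pairs which lie in an edge of $B$, or in the projection of an edge of $L$.

\subsection{Graphs and Tur\'an densities}\label{sec:known}
We first show how the upper bounds of~\cite{ABGKM} follow from Theorem~\ref{thm:main}. Let $k=2$, $\chi(H)=r\ge3$ and $\delta=\delta(T)$. Let $X'=\{v:|P_v|>|Q|/2\}$ and $x'=|X'|/|V|$, so that $\delta\le(x+x')/2\le x$. For $v\in X'$ there is a $q$ with $\sigma_1q,\sigma_2q\in P_v$. Moreover, any $i$ vertices of $B$ have a common neighbour in every set of relative size greater than $i(1-\delta)$.

If $\delta>\frac{2r-5}{2r-3}$, then $x>(r-2)(1-\delta)$ or $x'>(r-3)(1-\delta)$. In the first case $B[X]$ contains $K_{r-1}$, and $H$ maps to $T$ with a colour class as $S$. In the second case $B[X']$ contains $K_{r-2}$. Then $H$ maps to $T$ whenever deleting $r-2$ independent sets from $H$ leaves a forest: take this forest as $S$, and order its edges according to a bipartition.

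If $\delta>\frac{r-3}{r-2}$, then $x>(r-3)(1-\delta)$ and $x'>(r-4)(1-\delta)$. So $B[X]$ contains a copy of $K_{r-2}$ with $r-3$ vertices in $X'$. The same map now works provided that each vertex in the last independent set has neighbours in only one class of each tree, since $\psi$ may be chosen separately for each tree. This is the $r$-near-acyclic case of~\cite{ABGKM}.

\smallskip
Now let $k\ge3$, and suppose that no splitting of a member of $\cH$ contains an edge. This holds for $K_4^{(3)}$. It also holds for the family obtained from any finite family by doubling every vertex, an operation which preserves the Tur\'an density $\pi(\cH)$. It is standard that there are $k$-graphs $B$, with $\delta(B)$ arbitrarily close to $\pi(\cH)$, which admit no homomorphism from a member of $\cH$. Taking $|Q|=1$, and letting $L$ be the link of a vertex of $B$, gives an $\cH$-free template. Hence $\delta_\chi(\cH)=\pi(\cH)$.

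\subsection{A counting lemma}
We shall use Zykov's theorem~\cite{Zyk} that a $K_k$-free graph on $m$ vertices contains at most $(m/(k-1))^{k-1}$ copies of $K_{k-1}$. For $z\in V\setminus X$, let $B_z$ be the link of $z$ in $B$, restricted to $X$.

\begin{lemma}\label{lem:count}
Let $k\ge3$. Suppose that $X$ spans no edge of $B$, and that each $B_z$ has a $K_k$-free shadow. Suppose also that, whenever $z,z'\notin X$ lie in a common edge of $B$, the links $B_z$ and $B_{z'}$ are edge-disjoint and their union has a $K_k$-free shadow. If $1-x\le(x/(k-1))^{k-1}$, then
\[
\delta(B)\le(k-1)!\,(1-x)\Big(\frac x{k-1}\Big)^{k-2}.
\]
\end{lemma}

\begin{proof}
Put $n=|V|$, $w=1-x$ and $\kappa=(x/(k-1))^{k-1}$. We may assume that $w>0$. Let $B_z$ have $\kappa_zn^{k-1}$ edges, and write $z\sim z'$ if $z\ne z'$ lie in a common edge. By Zykov's theorem $\kappa_z\le\kappa$, and $\kappa_z+\kappa_{z'}\le\kappa$ whenever $z\sim z'$.

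Count separately the edges with one vertex outside $X$ and those with more. Summing over ordered pairs, we obtain
\[
e(B)\le n^{k-2}\sum_{z,z'\notin X}\Big(\frac{\kappa_z+\kappa_{z'}}{2w}+\frac{\mathbf 1[z\sim z']}2\Big)\le n^{k-2}(wn)^2\frac\kappa w=w\kappa n^k,
\]
where we used $w\le\kappa$. Each edge has at most $k-1$ vertices in $X$. So some vertex of $X$ lies in at most $(k-1)w\kappa n^{k-1}/x$ edges, as required.
\end{proof}

\subsection{The smallest positive threshold}
Define a template $T_0$ as follows. Let $B$ be complete $k$-partite, with $|V_1|=1$ and $|V_2|=\dots=|V_k|=k^{k-1}$. Let $Q=\Z_k$ and $\sigma_j(q)=q+j$. Let the edges of $L$ be the sets $\{(v_2,0),\dots,(v_k,0)\}$ with $v_i\in V_i$. Then $\delta(B)=d(L)=c_k$.

Suppose that $H$ maps to $T_0$. Move $\phi^{-1}(V_1)$ into $S$, setting $f_y=0$ for each new vertex $y$ of $S$. This gives a partition of $V(H)$ into $W_1=S$ and $W_i=\phi^{-1}(V_i)$, $2\le i\le k$, with the following properties.
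\begin{enumerate}[label=(P\arabic*)]
\item Every edge is transversal or lies inside $W_1$, and $H[W_1]$ is a hyperforest.
\item There is a map $c\colon W_1\to\Z_k$ which is bijective on each edge of $H[W_1]$, and for each component $K$ of $H[W_1]$ and each $a\notin W_1$ there is a value $c_K(a)$, such that $c(y)=c_K(a)$ whenever $y\in K$ shares an edge with $a$.
\end{enumerate}
Indeed, by (c) we can write $f_y(a)=c(y)-c_K(a)$ on each component, and by (b) this is zero when $y$ and $a$ share an edge. Conditions (P1) and (P2) are exactly those in the characterisation of Gishboliner and Wei~\cite{GW}.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Suppose that $H$ satisfies (P1) and (P2). Let $T$ be any template with $\delta(T)>0$, and let $\{(v_2,q_2),\dots,(v_k,q_k)\}\in L$. Then $H$ maps to $T$: take $S=W_1$, and for $a\in W_i$ and $y\in K$ set
\[
\phi(a)=v_i\qquad\text{and}\qquad f_y(a)=\sigma_{c(y)}\sigma_{c_K(a)}^{-1}(q_i),
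\]
with indices modulo $k$. By Theorem~\ref{thm:main}, it follows that $\delta_\chi(\cH)=0$ if some member of $\cH$ maps to $T_0$, and that $\delta_\chi(\cH)\ge c_k$ otherwise.

It remains to find a family with threshold $c_k$. For $k=2$ we may take the triangle, so let $k\ge3$. Let $\cH$ consist of all $k$-graphs with at most $k^3$ vertices which do not map to $T_0$. We point out two kinds of members of $\cH$.

First, the shadow of a $k$-graph satisfying (P1) and (P2) contains no $K_{k+1}$. Two vertices of such a clique would lie in $W_1$, and hence in a common edge of $H[W_1]$. By (P2) the whole clique would then lie in $W_1$, but the shadow of a hyperforest is $K_{k+1}$-free.

Second, define $H^*$ as follows. Take an edge $e=\{y_1,\dots,y_k\}$, a vertex $z$, and disjoint $(k-1)$-sets $A_1,\dots,A_k$, with the edges $A_j\cup\{y_j\}$ and $A_j\cup\{z\}$. Add a vertex $a$ and two more edges, containing $\{y_1,a\}$ and $\{y_2,a\}$ and otherwise consisting of new vertices. Under (P1), two edges sharing $k-1$ vertices must both be transversal. So every $y_j$ is in the same class as $z$, and hence $e\subset W_1$. Now (P2) forces $a\in W_1$, which creates a cycle in $W_1$. Thus $H^*\in\cH$.

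Let $T$ be $\cH$-free. Then $\Gamma$ is $K_{k+1}$-free. Otherwise we could cover each pair of the clique by its own edge, using a new vertex of $S$ when the pair comes from $L$, and obtain a $k$-graph of the first kind which maps to $T$. Similarly $\Gamma[X]$ is $K_k$-free, since a vertex of $S$ can be joined to each vertex of a clique in $X$ by its own edge.

Moreover, $|P_v|\le|Q|/k$ for every $v$. Otherwise two of the sets $\sigma_j^{-1}P_v$ intersect, and then $H^*$ maps to $T$ with $S=e\cup\{z\}$ and $\phi(a)=v$. Zykov's theorem now gives
\[
d(L)\le(k-1)!\Big(\frac x{k(k-1)}\Big)^{k-1}.
\]

Suppose that $\delta(T)>c_k$, and put $u=k^{k-1}/((k-1)k^{k-1}+1)\ge1/k$. Then $x>(k-1)u$, and so
\[
1-x<u/k^{k-1}\le u^{k-1}<\big(x/(k-1)\big)^{k-1}.
\]
The other hypotheses of Lemma~\ref{lem:count} follow from the two properties of $\Gamma$. The bound in that lemma is decreasing in $x$ for $x\ge(k-1)/k$, and equals $c_k$ at $x=(k-1)u$. Hence $\delta(B)<c_k$, a contradiction.
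\end{proof}

\subsection{The fan}
Up to symmetry, the only splittings of the fan which contain an edge are $\{a,b,c\}$ and $\{o,a,a'\}$.

\begin{proof}[Proof of Theorem~\ref{thm:fan}]
For the lower bound, let $B$ be complete $3$-partite with parts $V_1,V_2,V_3$ of sizes $1,4,4$. Let $Q=\Z_2^2$, and let $\sigma_1,\sigma_2,\sigma_3$ be the translations by $(0,0)$, $(0,1)$ and $(1,0)$. Join $(u,q)$ to $(v,q')$ in $L$ if $u\in V_2$, $v\in V_3$, the first coordinate of $q$ is zero, and the second coordinate of $q'$ is zero. This template has degree $8/81$.

Suppose that the fan maps to it. If $S$ contains no edge, then adding $S$ to $\phi^{-1}(V_1)$ shows that the fan is $3$-partite, which is false. If $S=\{a,b,c\}$, then $f_a(o)$, $f_b(o)$ and $f_c(o)$ agree in one coordinate, although they are distinct by (c). If $S=\{o,a,a'\}$, then we may assume that $\phi(b)\in V_2$ and $\phi(c)\in V_3$. By (c), $f_o-f_a$ is a non-zero constant. But evaluating it at $b$ and at $c$ shows that both of its coordinates are zero. So the template is fan-free.

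For the upper bound, let $T$ be any fan-free template, and let $\Lambda$ be the projection of $L$ to $V$. The following statements hold, because a failure would give a map from the fan with the indicated splitting.
\begin{enumerate}[label=(\roman*)]
\item No vertex is adjacent in $\Gamma$ to all three vertices of an edge of $B$. (Use $S\subset\{a',b',c'\}$.)
\item $X$ spans no edge of $B$. (Use $S=\{o\}$.)
\item $\Lambda$ is triangle-free. (Use $S=\{a,b',c'\}$.)
\item The set $s(v,q):=\{j:\sigma_jq\in P_v\}$ is never all of $[3]$. (Use $S=\{a,b,c\}$.)
\item If $(u,\sigma_jq)$ and $(v,\sigma_jq')$ are adjacent in $L$, then $s(u,q)\cap s(v,q')=\{j\}$. (Use $S=\{o,a,a'\}$, with $\phi(b)=u$ and $\phi(c)=v$.)
\end{enumerate}

Fix $uv\in\Lambda$, choose $q,q'\in Q$ independently at random, and put $s=s(u,q)$ and $s'=s(v,q')$. By (v), the proportion of pairs in $(\{u\}\times Q)\times(\{v\}\times Q)$ which lie in $L$ is at most $\frac13\Pr(|s\cap s'|=1)$.

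Each $j\in[3]$ is equally likely to belong to $s$. By (iv), this means that $\Pr(s=\{j\})-\Pr(s=[3]\setminus\{j\})$ does not depend on $j$. The law of $s$, and likewise that of $s'$, is therefore a mixture of laws of four kinds:
\begin{itemize}
\item the point mass at $\emptyset$;
\item the uniform law on singletons;
\item the uniform law on pairs;
\item for some $j$, the uniform law on the two sets $\{j\}$ and $[3]\setminus\{j\}$.
\end{itemize}
If either law is of one of the first three kinds, then $\Pr(|s\cap s'|=1)\le2/3$. If both are of the last kind, then this probability is $1/4$ or $3/4$. So it is always at most $3/4$, and by (iii) and Mantel's theorem,
\[
d(L)\le\frac14\cdot\frac{x^2}2.
\]

Suppose that $\delta(T)>8/81$, so that $x>8/9$ and $1-x\le(x/2)^2$. By (i), no link $B_z$ contains two edges of a triangle of $\Gamma$, so the union of any two links is triangle-free. Also by (i), vertices which lie in a common edge have edge-disjoint links. Hence Lemma~\ref{lem:count} applies, and gives $\delta(B)\le x(1-x)<8/81$. This contradiction completes the proof.
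\end{proof}

\section{Open questions}\label{sec:open}

Theorem~\ref{thm:main} turns each chromatic threshold into an extremal problem about templates, but that problem may still be hard. An attractive case is the Fano plane, which was also considered in~\cite{BBHLM}.

Let $V=V_0\cup V_1\cup V_2$, where $|V_0|/|V|$ is close to $\sqrt2-1$ and $|V_1|=|V_2|$. Let $B$ consist of all triples which meet both $V_0$ and its complement. Let $|Q|=1$, and let $L$ be the complete $3$-partite graph with parts $V_0,V_1,V_2$. A splitting of the Fano plane is empty, a point or a line. A map of one of the first two kinds would give a proper $2$-colouring, and one of the third kind would give a copy of $K_4$ in $L$. So the threshold is at least the limit of the degrees of these templates, which is $4\sqrt2-5$.

\begin{prob}
Is the chromatic threshold of the Fano plane equal to $4\sqrt2-5$?
\end{prob}

For $k\ge3$, the family which attains $c_k$ in Theorem~\ref{thm:gap} has many members.

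\begin{prob}
For $k\ge3$, determine the infimum of the positive chromatic thresholds of single $k$-graphs.
\end{prob}

Our proof uses hypergraph regularity in two places, and so it gives a very poor bound on $M$.

\begin{prob}
If $G$ is $\cH$-free and $\delta(G)\ge\delta_\chi(\cH)+\eps$, how large can $\chi(G)$ be, as a function of $\eps$?
\end{prob}

Finally, one may ask for a version of Theorem~\ref{thm:main} with minimum codegree in place of minimum degree. Pairs of vertices in the small part would then need large links of their own, so a richer notion of template seems to be required.

\end{document}
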